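# The centro-affine Hadwiger problem without regularity: volume, polar volume and Milnor K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we classify all $\mathrm{SL}(n)$ invariant valuations on convex polytopes in $\mathbb R^n$ that contain the origin in their interiors. No regularity is assumed, and the values may lie in any abelian group. This solves an open problem stated by Ludwig. Besides the Euler characteristic, the volume and the polar volume, there is exactly one further invariant. It is an explicit sum over flags of faces, with values in the Milnor K-theory of $\mathbb R$.

## 1. Introduction

Let $\mathcal P^n_{(o)}$ be the set of convex polytopes in $\mathbb R^n$ that contain the origin in their interiors. A map $Z$ from $\mathcal P^n_{(o)}$ to an abelian group is a *valuation* if
$$Z(P\cup Q)+Z(P\cap Q)=Z(P)+Z(Q)$$
whenever $P,Q,P\cup Q\in\mathcal P^n_{(o)}$. The Euler characteristic $\chi(P)=1$, the volume $V(P)$ and the volume $V^*(P)=V(P^*)$ of the polar body are $\mathrm{SL}(n)$ invariant valuations.

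### Previous results

Ludwig [5] classified the real valued $\mathrm{SL}(n)$ invariant valuations on $\mathcal P^n_{(o)}$ that are Borel measurable and homogeneous. Haberl and Parapatits removed homogeneity, first for upper semicontinuous valuations [1] and then for measurable ones [2]. Theirs is the best previously known result:

> For $n\ge2$, every Borel measurable, $\mathrm{SL}(n)$ invariant valuation $\mathcal P^n_{(o)}\to\mathbb R$ is a linear combination of $\chi$, $V$ and $V^*$.

Classifications without regularity are known on larger domains, where the origin may lie on the boundary. See Ludwig and Reitzner [7] for scalars and Li, Ma and Wang [4] for contravariant vectors. Those proofs cut polytopes by hyperplanes through the origin, which is impossible within $\mathcal P^n_{(o)}$. In her survey [6, §2.1], Ludwig states the Haberl–Parapatits theorem and says of its regularity assumption: "It is an open problem to establish a complete classification without such assumption."

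We solve this problem. The natural guess is that one only has to replace multiples of $V$ and $V^*$ by additive functions of them. This guess is false in every dimension $n\ge2$.

### The new invariant

Let $K=\bigoplus_{n\ge0}K_n$ be the graded ring generated by degree one symbols $\{a\}$, $a\in\mathbb R^\times$, subject to
$$\{ab\}=\{a\}+\{b\},\qquad \{a\}\{1-a\}=0\quad(a\ne0,1),\qquad \{-1\}=0 .$$
The second relation is the *Steinberg relation*. Thus $K$ is the Milnor K-ring $K^M_*(\mathbb R)$ of [8] modulo the 2-torsion element $\{-1\}$.

For $a\ne 1$ we have $\{a\}=\{1-a\}-\{1-a^{-1}\}$. It follows that $\{a\}\{a\}=0$, and hence that $\{a\}\{b\}=-\{b\}\{a\}$. For $n\geq1$ the group $K_n$ is divisible, because $\{a\}=\{|a|\}$.

Call a basis $x_1,\dots,x_n$ of linear forms *generic* for $P\in\mathcal P^n_{(o)}$ if, for $1\le k\le n$ and every face $F$ of dimension $k-1$, any $k$ of the functions $1,x_1,\dots,x_n$ are linearly independent on $\operatorname{aff}F$. Since $0\notin\operatorname{aff}F$, this is a nonempty Zariski open condition.

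For a generic basis, $\operatorname{aff}F$ contains exactly one point $z(F)$ with $x_1=\dots=x_{k-1}=0$, and
$$t(F):=x_k(z(F))\neq0 .$$

A *flag* of $P$ is a chain of faces $\mathbf F=(F_0\subset\dots\subset F_n=P)$ with $\dim F_j=j$. Put $\varepsilon(\mathbf F)=\operatorname{sgn}\det(w_1,\dots,w_n)$, where $w_j$ is parallel to $F_j$ and points out of $F_j$ across $F_{j-1}$. Define
$$\kappa(P)=\sum_{\mathbf F}\varepsilon(\mathbf F)\,\{t(F_0)\}\{t(F_1)\}\cdots\{t(F_{n-1})\}\in K_n. \tag{1}$$

**Theorem 1.** *Let $n\ge2$.*

*(i) The element $\kappa(P)$ does not depend on the generic basis. The map $\kappa$ is a valuation, $\kappa(gP)=\operatorname{sgn}(\det g)\,\kappa(P)$ for $g\in\mathrm{GL}(n)$, and for $a_i<0<b_i$,*
$$\kappa\big([a_1,b_1]\times\dots\times[a_n,b_n]\big)=\{b_1/a_1\}\cdots\{b_n/a_n\}. \tag{2}$$

*(ii) Let $A$ be an abelian group. A map $Z:\mathcal P^n_{(o)}\to A$ is an $\mathrm{SL}(n)$ invariant valuation if and only if there are $c\in A$ and additive maps $\zeta,\eta:\mathbb R\to A$ and $\psi:K_n\to A$ such that*
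$$Z(P)=c+\zeta(V(P))+\eta(V(P^*))+\psi(\kappa(P))$$
*for all $P\in\mathcal P^n_{(o)}$. The data $c,\zeta,\eta,\psi$ are uniquely determined by $Z$.*

The last term is needed already for $A=\mathbb R$. Take algebraically independent $\tau_1,\dots,\tau_n>0$. Using a transcendence basis, choose derivations $D_i:\mathbb R\to\mathbb R$ with $D_i\tau_j=\delta_{ij}$. The formula
$$\psi(\{a_1\}\cdots\{a_n\})=\det(D_ia_j/a_j)$$
respects the relations of $K$. The valuation $\psi\circ\kappa$ takes the value $1/(\tau_1\cdots\tau_n)$ on $\prod_i[-1,\tau_i]$, and the opposite value on a mirror image of this box. So it is not a function of $V$ and $V^*$.

**Corollary 2.** *Let $n\geq 2$ and let $Z:\mathcal P^n_{(o)}\to A$ be an $\mathrm{SL}(n)$ invariant valuation.*

*(a) $Z$ is invariant under reflections if and only if $Z=c+\zeta\circ V+\eta\circ V^*$ with additive $\zeta,\eta$.*

*(b) $Z$ is invariant under positive dilations if and only if $Z=c+\psi\circ\kappa$ with additive $\psi$. Every $\mathrm{GL}(n)$ invariant valuation is constant.*

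*(c) Let $A=\mathbb R$. Suppose that $Z$ is bounded on a family of boxes $\prod_i[a_i,b_i]$ whose parameters form a measurable set of positive Lebesgue measure in $\mathbb R^{2n}$. Then $Z$ is a linear combination of $\chi$, $V$ and $V^*$.*

Part (c) contains the Haberl–Parapatits theorem, which we do not use.

### Method

As in Li, Ma and Wang [4], dissections and stabilizers force Cauchy equations. All solutions of these equations are kept, and they are realized by explicit sums over faces. Here we must use cuts that avoid the origin. Two descriptions of one triangle then give the Cauchy equation for the polar volume and also the Steinberg relation.

Additivity in a shear parameter, and evaluating a triangle in two ways, also occur in [1, 2]. The algebra in Sections 5 and 6 is modelled on computations in Milnor–Witt K-theory, notably Schlichting's presentation by the augmentation ideal [9] and Hutchinson and Tao's separation of additive and multiplicative parts [3]. No theorem of these papers is needed. Apart from elementary facts, we use only the classical extension theorem quoted in the proof of Lemma 3.

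## 2. A scissors congruence algebra

Call a full-dimensional polytope *admissible* if none of its facet hyperplanes contains the origin. Let $\mathcal F_n$ be the group of functions $\mathbb R^n\to\mathbb Z$ with bounded support that are constant on the chambers of some finite arrangement of hyperplanes missing the origin. Functions that agree almost everywhere are identified. The indicators of admissible polytopes generate $\mathcal F_n$.

**Lemma 3.** *For every valuation $Z:\mathcal P^n_{(o)}\to A$ there is a unique homomorphism $\mathcal F_n\to A$ with $1_P\mapsto Z(P)$ for all $P\in\mathcal P^n_{(o)}$.*

*Proof.* The indicator of a bounded chamber is, almost everywhere, a product of the indicator of a large centered cube and factors $1_H$ or $1-1_H$. Here each $H$ is a closed halfspace with the origin in its interior. Expanding the product shows that the $1_P$ with $P\in\mathcal P^n_{(o)}$ generate $\mathcal F_n$.

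Suppose that $\sum m_i1_{P_i}=0$ almost everywhere, with $P_i\in\mathcal P^n_{(o)}$. For any $x$ and any $\lambda<1$ close enough to $1$, each $1_{P_i}$ has the constant value $1_{P_i}(x)$ near $\lambda x$. So the relation holds everywhere.

Choose $C\in\mathcal P^n_{(o)}$ contained in all $P_i$. For an arbitrary nonempty polytope $P$ put $\nu(P)=Z(\operatorname{conv}(C\cup P))$, and put $\nu(\varnothing)=0$. If $P\cup Q$ is convex, the support functions satisfy $h_{P\cup Q}=\max(h_P,h_Q)$ and $h_{P\cap Q}=\min(h_P,h_Q)$. Taking the convex hull with $C$ preserves such unions, and by these formulas it also preserves the intersections. Hence $\nu$ is a valuation on all polytopes.

The extension theorem [10, Theorems 6.2.1 and 6.2.3] says that a valuation on all polytopes, with values in an abelian group, respects every integer linear relation among indicator functions. Thus $\sum m_iZ(P_i)=\sum m_i\nu(P_i)=0$. ∎

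Let $\mathrm{GL}(n)$ act on $\mathcal F_n$ by $(gf)(x)=\operatorname{sgn}(\det g)f(g^{-1}x)$, and put
$$G_n=\mathcal F_n\big/\operatorname{span}_{\mathbb Z}\{gf-f:\ g\in\mathrm{SL}(n),\ f\in\mathcal F_n\}.$$
By Lemma 3, $\mathrm{SL}(n)$ invariant valuations with values in $A$ are the same as homomorphisms $G_n\to A$. We use the same letter for both.

Let $\Lambda=\mathbb Z[\mathbb R^\times]$ be the group ring, with basis $[t]$, $t\in\mathbb R^\times$. Its augmentation ideal $I$ is additively generated by the elements
$$\langle t\rangle=[t]-1 .$$
For $j\in\mathbb Z$, let $v_j:\Lambda\to\mathbb R$ be the ring homomorphism $[t]\mapsto t^j$. The group $G_n$ is a $\Lambda$-module, in which $[t]$ acts as any matrix of determinant $t$.

We write oriented intervals as $J(y;p,q)=1_{\{y\le q\}}-1_{\{y\le p\}}$. For almost all $y$,
$$J(y;p,q)+J(y;q,r)=J(y;p,r),\qquad \operatorname{sgn}(t)\,J(y/t;p,q)=J(y;tp,tq).$$
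The assignment $[q]-[p]\mapsto J(\cdot\,;p,q)$ identifies $I$ with $\mathcal F_1=G_1$ as a $\Lambda$-module. Under this identification, $\int\alpha(x)x^{j-1}dx=v_j(\alpha)/j$ for $j\geq1$.

The product $(f\times f')(x,y)=f(x)f'(y)$ induces associative $\Lambda$-bilinear maps $G_m\times G_k\to G_{m+k}$. We put $G_0=\Lambda$. Interchanging the two blocks of coordinates gives
$$f'\times f=(-[-1])^{mk}\,f\times f'\qquad(f\in G_m,\ f'\in G_k). \tag{3}$$
Juxtaposition, as in $\alpha\beta$, denotes multiplication by an element of $\Lambda$. It is different from $\times$.

**Lemma 4.** *Let $j\ge1$, and let $b:I\times\mathbb R\to A$ be biadditive with $b([t]\alpha,\sigma)=b(\alpha,t^j\sigma)$ for all $t\ne 0$. Then there is an additive $\varphi:\mathbb R\to A$ with*
$$b(\alpha,\sigma)=\varphi\Big(\int\alpha(x)\,\sigma x^{j-1}dx\Big).$$

*Proof.* We have $b(\beta\alpha,\sigma)=b(\alpha,v_j(\beta)\sigma)$ for all $\beta\in\Lambda$. With $d=2^j-1$ this gives
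$$b(\alpha,\sigma)=b(\langle2\rangle\alpha,\sigma/d)=b(\langle2\rangle,v_j(\alpha)\sigma/d).\qquad∎$$

## 3. Proof of Theorem 1(i)

It is convenient to allow bases $x_1,\dots,x_n$ with coefficients in the rational function field $L=\mathbb R(\delta)$. Genericity, $z(F)\in L^n$ and $t(F)\in L^\times$ are defined as before, after extending scalars.

For $u\in L^\times$, let $\operatorname{lc}u\in\mathbb R^\times$ be the lowest nonzero coefficient of its Laurent expansion at $\delta=0$. Put $\{u\}=\{\operatorname{lc}u\}$. Then $\{uu'\}=\{u\}+\{u'\}$.

The Steinberg relation $\{u\}\{1-u\}=0$ still holds for $u\ne0,1$. If $u(0)$ is $0$ or $1$, one factor vanishes. If $u$ has a pole at $0$, the two factors are equal. Otherwise this is the Steinberg relation for $u(0)$.

We use the following cancellation rule.

**(C)** *Fix $0\le j\le n-1$. If $h(\mathbf F)$ takes equal values on flags that differ only in $F_j$, then $\sum_{\mathbf F}\varepsilon(\mathbf F)h(\mathbf F)=0$.*

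Indeed, each flag has exactly one partner that differs from it only in $F_j$, and the two have opposite signs. For $j=0$ the vector $w_1$ is reversed. For $j\ge1$ the vectors can be chosen so that $w_j$ and $w_{j+1}$ are interchanged.

### Independence of the basis

We consider two moves between generic bases.

*First move: replace $x_n$ by $ax_n+\sum_{j<n}a_jx_j$, where $a\neq0$.* This multiplies $t(F)$ by $a$ if $F$ is a facet, and changes no other $t(F)$. The sum (1) changes by
$$\sum_{\mathbf F}\varepsilon(\mathbf F)\{t(F_0)\}\cdots\{t(F_{n-2})\}\{a\},$$
which is zero by (C).

*Second move: interchange $x_k$ and $x_{k+1}$.* Write $t'$ for the new values. Only the faces $F_{k-1}$ and $F_k$ of a flag are affected. Put
$$X=t(F_{k-1}),\qquad Y=t'(F_{k-1}),\qquad q=t(F_k),\qquad p=t'(F_k).$$
The equations $x_1=\dots=x_{k-1}=0$ define a line in $\operatorname{aff}F_k$. It contains points at which $(x_k,x_{k+1})$ equals $(0,q)$, $(p,0)$ and $(X,Y)$. Hence $X/p+Y/q=1$, and so $\{X/p\}\{Y/q\}=0$. Expanding gives
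$$\{X\}\{q\}-\{Y\}\{p\}=\{X\}\{Y\}+\{p\}\{q\}.$$
The first term on the right does not depend on $F_k$, and the second does not depend on $F_{k-1}$. By (C), the sum (1) is unchanged.

Genericity is preserved by permutations. So (1) takes the same value on any two generic bases that differ in one member.

Now let $x$ and $x'$ be arbitrary generic bases. Choose $y$ such that all the tuples
$$(y_1,\dots,y_j,x_{j+1},\dots,x_n)\qquad\text{and}\qquad(y_1,\dots,y_j,x'_{j+1},\dots,x'_n)$$
are generic bases. This asks that finitely many polynomials in $y$ be nonzero. It is possible because each of them is nonzero at $y=x$ or at $y=x'$. Thus $x$, $y$ and $x'$ all give the same value.

Using the basis $x_i\circ g^{-1}$ for $gP$, we obtain $\kappa(gP)=\operatorname{sgn}(\det g)\kappa(P)$.

### The valuation property

The argument is the usual one for Hadwiger's flag invariants. Let $\mathbf A=(A_0\subset\dots\subset A_n=\mathbb R^n)$ be a chain of affine subspaces with $\dim A_j=j$. Put $\varepsilon_{\mathbf A}(P)=\varepsilon(\mathbf F)$ if $P$ has a flag with $\operatorname{aff}F_j=A_j$ for all $j$. Otherwise put $\varepsilon_{\mathbf A}(P)=0$.

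Choose a unit vector $w_j$ parallel to $A_j$ and orthogonal to $A_{j-1}$. For a function $f$ on $A_j$ that is constant on the chambers of a finite arrangement, define its jump by
$$(\partial_jf)(x)=\lim_{h\downarrow0}\big(f(x-hw_j)-f(x+hw_j)\big)\qquad\text{for almost all }x\in A_{j-1}.$$
If $F\subset A_j$ is a $j$-polytope with a facet $F'\subset A_{j-1}$ of outer normal $\pm w_j$, then $\partial_j1_F=\pm1_{F'}$. If there is no such facet, then $\partial_j1_F=0$. Therefore
$$\varepsilon_{\mathbf A}(P)=\det(w_1,\dots,w_n)\,\partial_1\cdots\partial_n1_P ,$$
and this is additive in $1_P$.

Choose one basis that is generic for $P$, $Q$, $P\cup Q$ and $P\cap Q$. The number $t(F)$ depends only on $\operatorname{aff}F$. On these four polytopes, $\kappa$ is therefore one fixed finite combination of the functions $\varepsilon_{\mathbf A}$, with coefficients in $K_n$. This proves the valuation property.

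### Boxes

Let $y_1,\dots,y_n$ be the standard coordinates, and put
$$x_i=\sum_{j=1}^n j^{\,i-1}\delta^jy_j .$$
On a face $F$ of the box of dimension $k-1$, the coordinates indexed by a set $S$ with $|S|=k-1$ are free. The others have values $y_j=c_j\in\{a_j,b_j\}$.

All minors of the matrix $(j^{\,i-1})$ are nonzero, by Descartes' rule of signs. Express affine functions on $F$ in the basis consisting of $1$ and the $\delta^jy_j$, $j\in S$. The determinant of $1$ and $k-1$ of the $x_i$ is such a minor, up to sign. The determinant of $k$ of the $x_i$ has the form $\sum_{j\notin S}\pm c_j\mu_j\delta^j$, where the $\mu_j$ are minors. Both determinants are nonzero, so the basis is generic.

Put $q_S(z)=\prod_{i\in S}(z-i)$. The form $\sum_jq_S(j)\delta^jy_j$ equals $x_k$ plus a combination of $x_1,\dots,x_{k-1}$. Evaluating it at $z(F)$ gives
$$t(F)=\sum_{j\notin S}q_S(j)c_j\delta^j,\qquad \{t(F)\}=\{q_S(m)c_m\},\quad m=\min\{j:j\notin S\}.$$

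A flag of the box is given by a vertex $(c_1,\dots,c_n)$ and the order $\pi(1),\dots,\pi(n)$ in which the coordinates are freed.

If $\pi\ne\mathrm{id}$, some index $j$ is freed while a smaller index is still fixed. Then $c_j$ occurs in none of the symbols, and the terms with $c_j=a_j$ and $c_j=b_j$ cancel.

The flags with $\pi=\mathrm{id}$ contribute
$$\prod_{k=1}^n\big(\{(k-1)!\,b_k\}-\{(k-1)!\,a_k\}\big).$$
This proves (2). ∎

## 4. Boxes generate

**Proposition 5.** *The group $G_n$ is generated by the products $\alpha_1\times\dots\times\alpha_n$ with $\alpha_i\in I$.*

*Proof.* Let $n\ge2$, and let $\overline G$ be the quotient of $G_n$ by the subgroup generated by all $f\times\alpha$ with $f\in G_{n-1}$ and $\alpha\in I$. By induction it suffices to show that $\overline G=0$.

Write $\lfloor f\rfloor\in\overline G$ for the class of $f\in\mathcal F_n$. The subgroup we divide by is a $\Lambda$-submodule. Hence the condition $\lfloor f\rfloor=0$ is $\mathrm{GL}(n)$ invariant.

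**Step 1: only slopes matter.** Let $y$ be any one coordinate, and let $z$ denote the others. Let $g\in\mathcal F_{n-1}$, let $c,c'\ne0$, and let $s,s'$ be linear forms in $z$.

The function $g(z)J(y;c+s(z),c'+s(z))$ is a sheared product, so its class is zero. We may therefore change nonzero intercepts freely. A further shear gives
$$\lfloor g(z)J(y;c+s,c'+s')\rfloor=\lfloor g(z)J(y;1,1+s'-s)\rfloor. \tag{4}$$
Since $J(y;1,1+s+s')=J(y;1,1+s)+J(y;1+s,1+s+s')$, it follows that $\lfloor g(z)J(y;1,1+s)\rfloor$ is additive in $s$.

**Step 2: several slopes.** Let $m+k=n$ with $m\ge1$. For $f\in\mathcal F_m$ and linear forms $s_1,\dots,s_k$ on $\mathbb R^m$, put
$$\Phi_k(f;s_1,\dots,s_k)=\Big\lfloor f(x)\prod_{i=1}^kJ\big(y_i;1,1+s_i(x)\big)\Big\rfloor .$$
By Step 1 this is additive in each argument, and each intercept $1$ may be replaced by any nonzero number.

The map $(y_i,y_j)\mapsto(ty_i,y_j/t)$ shows that $(s_i,s_j)$ may be replaced by $(ts_i,s_j/t)$. The rotation $(y_i,y_j)\mapsto(-y_j,y_i)$ gives
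$$\Phi_k(f;\dots,s_i,\dots,s_j,\dots)=-\Phi_k(f;\dots,-s_j,\dots,s_i,\dots).$$
Thus $\Phi_k$ is multiadditive and symmetric in the $s_i$, and real scalars can be moved from one $s_i$ to another. It therefore factors through an additive map on the $k$th symmetric power over $\mathbb R$.

So for $k\ge1$ we obtain a biadditive function $\Phi_k(f;p)$, where $p$ is a homogeneous polynomial of degree $k$ on $\mathbb R^m$, with
$$\Phi_k(f;s_1\cdots s_k)=\Phi_k(f;s_1,\dots,s_k).$$
For $k=0$ we use only $p=1$, and put $\Phi_0(f;1)=\lfloor f\rfloor$. In all cases $\Phi_k(f\circ g;p\circ g)=\Phi_k(f;p)$ for $g\in\mathrm{SL}(m)$. Our goal is to prove $\Phi_0=0$.

**Step 3: a recursion.** Let $m\ge2$ and let $Q\subset\mathbb R^m$ be admissible. Call a linear hyperplane *exceptional* if it is parallel to a facet of $Q$, or is the linear span of an $(m-2)$-face of $Q$.

Call $p$ *good* if $p=\sigma s^k$, where $\sigma\in\mathbb R$ and $s\ne0$ is a linear form whose kernel is not exceptional. These forms $s$ are dense, and the $k$th powers of all linear forms span the homogeneous polynomials of degree $k$. Hence every $p$ is a sum of good polynomials. For $k=0$, the polynomial $p=1$ is good.

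Let $p=\sigma s^k$ be good. Choose a vector in $\ker s$ outside all exceptional hyperplanes. After an $\mathrm{SL}(m)$ change of coordinates, this vector is $e_m$. Write $x=(x',x_m)$ and $\pi(x)=x'$. Then $p$ depends only on $x'$.

Each facet $F$ of $Q$ lies in a graph $x_m=c_F+r_F(x')$, with $r_F$ linear and $c_F\neq0$. Its projection $\pi F$ is admissible. Otherwise the affine hull of some $(m-2)$-face would contain a multiple of $e_m$. That multiple would be nonzero because $Q$ is admissible, contrary to the choice of $e_m$.

Put $\epsilon_F=1$ for upper facets and $\epsilon_F=-1$ for lower facets. Almost everywhere,
$$1_Q(x)=\sum_F\epsilon_F\,1_{\pi F}(x')\,J\big(x_m;1,c_F+r_F(x')\big).$$
Together with (4), this yields
$$\Phi_k(1_Q;p)=\sum_F\epsilon_F\,\Phi_{k+1}(1_{\pi F};r_Fp). \tag{5}$$
Thus $\Phi_{k+1}=0$ implies $\Phi_k=0$. It remains to prove $\Phi_{n-1}=0$.

**Step 4: the case $m=1$.** The map $(x,y_1)\mapsto(tx,y_1/t)$ gives
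$$\Phi_{n-1}(\alpha;\sigma x^{n-1})=\Phi_{n-1}([t]\alpha;t^{-n}\sigma x^{n-1}).$$
By Lemma 4 there is an additive $\phi:\mathbb R\to\overline G$ with $\Phi_{n-1}(\alpha;p)=\phi(\int\alpha p)$.

Apply (5) with $m=2$ and $p$ good. In the coordinates of Step 3 we have $p=\sigma x_1^{n-2}$, and $r_F(x_1)\,dx_1=x_1\,dx_2$ along the edge $F$. With $\partial Q$ oriented counterclockwise, Green's formula gives
$$\Phi_{n-2}(1_Q;p)=\phi\Big(-\oint_{\partial Q}\sigma x_1^{n-1}dx_2\Big)=\phi\Big(-(n-1)\int_Qp\Big).$$
The first and last expressions are invariant under $\mathrm{SL}(2)$ changes of coordinates. So they agree for every good $p$, and by additivity they agree for every $p$.

Now take $Q=[1,2]\times[1,1+h]$ and $p=x_1^{n-2}$. The function defining $\Phi_{n-2}(1_Q;p)$ is the product of an interval in $x_2$ and a function of the other coordinates. Its class is therefore zero. Hence $\phi(-(2^{n-1}-1)h)=0$ for all $h>0$, and $\phi=0$. ∎

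## 5. Relations in the plane

For $\alpha\in I$, $\sigma\in\mathbb R$ and $c\neq0$, let $S(\alpha,\sigma)\in G_2$ be the class of $\alpha(x)J(y;c,c+\sigma x)$. This class does not depend on $c$. Indeed, the functions for $c$ and $c'$ differ by
$$\alpha(x)J(y;c'+\sigma x,c+\sigma x)-\alpha(x)J(y;c',c),$$
and these two terms are related by a shear.

As in Step 1 above, shearing shows that $S$ is biadditive. The matrices $\operatorname{diag}(t,1/t)$ and $\operatorname{diag}(1,t)$ give
$$S([t]\alpha,\sigma)=S(\alpha,t^2\sigma),\qquad [t]S(\alpha,\sigma)=S(\alpha,t\sigma).$$
By Lemma 4, $S(\alpha,\sigma)=\varphi(\int\alpha(x)\sigma x\,dx)$ for an additive map $\varphi:\mathbb R\to G_2$. It satisfies
$$[t]\varphi(a)=\varphi(ta),\qquad V(\varphi(a))=a. \tag{6}$$
Thus $U=\varphi(\mathbb R)$ is a $\Lambda$-submodule. Put
$$M=G_2/U,\qquad E=\langle\tfrac12\rangle\times\langle\tfrac12\rangle .$$

**Proposition 6.** *The following hold in $M$.*

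*(a) $\langle u\rangle\times\langle1-u\rangle=E$ for all $u\ne0,1$.*

*(b) For $t>0$, the element $[t]$ acts trivially on $M/\Lambda E$.*

*(c) The map $\omega:\mathbb R\to M$ given by $\omega(a)=[1/a]E$ for $a\ne0$ and $\omega(0)=0$ is additive.*

*Proof.* (a) By the definition of $U$, for $c,c'\neq0$ the function $\alpha(x)J(y;c+\sigma x,c'+\sigma'x)$ has class $\alpha\times([c']-[c])$ in $M$. The corresponding statement with $x$ and $y$ interchanged also holds, because $U$ is a $\Lambda$-submodule.

Let $u,v\ne0,1$. The triangle bounded by $x=u$, $y=v$ and $x+y=1$ has indicator
$$J(x;u,1-v)\,J(y;v,1-x)=J(x;u,1-y)\,J(y;v,1-u)$$
almost everywhere. Both sides vanish if $u+v=1$. Passing to $M$ gives
$$-\big(\langle1-v\rangle-\langle u\rangle\big)\times\langle v\rangle=-\langle u\rangle\times\big(\langle1-u\rangle-\langle v\rangle\big).$$
Hence $\langle1-v\rangle\times\langle v\rangle=\langle u\rangle\times\langle1-u\rangle$. Now take $v=\frac12$.

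(b) By Proposition 5, the elements $\alpha\times\beta$ generate $M$. By (3), $\beta\times\alpha=-[-1]\,\alpha\times\beta$. In particular $[-1]E=-E$.

By $\Lambda$-bilinearity, $\alpha(\beta\times\gamma)$ is symmetric in $\alpha,\beta,\gamma\in I$. Consequently $[-1]$ acts as $-1$ on $IM$.

Bilinearity also gives
$$\gamma\gamma'(\alpha\times\beta)=\alpha\beta(\gamma\times\gamma')\qquad(\alpha,\beta,\gamma,\gamma'\in I). \tag{7}$$
By (a) and (7), all the scalars $\langle u\rangle\langle1-u\rangle$ act on $M$ as one and the same operator $e$, given by
$$e(\alpha\times\beta)=\alpha\beta E .$$

For $u\ne0,1$ we have in $\Lambda$
$$\langle1-u\rangle=\langle-u\rangle+[-u]\langle1-u^{-1}\rangle,\qquad \langle u\rangle=-[u]\langle u^{-1}\rangle .$$
Applying (a) to $u$ and to $u^{-1}$ gives $E=\langle u\rangle\times\langle-u\rangle-[-u^2]E$. That is,
$$\langle u\rangle\times\langle-u\rangle=(1-[u^2])E .$$
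By (7), $\langle u\rangle\langle-u\rangle$ therefore acts on $M$ as $(1-[u^2])e$. On the other hand, since $[-1]$ acts as $-1$ on $IM$, it also acts as $(-[u]-1)([u]-1)=1-[u^2]$. Comparing the two, we find that
$$[t]\text{ acts trivially on }(1-e)M\text{ for all }t>0. \tag{8}$$
Since $eM\subset\Lambda E$, this proves (b).

(c) Put $w=2^{-1/2}$ and $z=(1-e)(\langle w\rangle\times\langle w\rangle)$. By (8),
$$\langle-1\rangle z=\langle w\rangle(1-e)(\langle-1\rangle\times\langle w\rangle)=0 .$$
So $[-1]z=z$, while (3) gives $[-1]z=-z$. Hence $2z=0$. Since $\langle\frac12\rangle=(1+[w])\langle w\rangle$, we obtain
$$(1-e)E=(1+[w])^2z=4z=0 .$$
Thus $\langle u\rangle\langle1-u\rangle E=E$, which means
$$[u(1-u)]E=[u]E+[1-u]E .$$
If $a$, $b$ and $a+b$ are nonzero, put $u=a/(a+b)$ and multiply by $[(a+b)/(ab)]$. This gives $\omega(a+b)=\omega(b)+\omega(a)$. The remaining cases follow from $\omega(0)=0$ and $[-1]E=-E$. ∎

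## 6. Proof of Theorem 1(ii)

By Lemma 3, Theorem 1(ii), including uniqueness, follows from the next statement.

**Theorem 7.** *For $n\ge2$, the map*
$$(V,V^*,\chi,\kappa):G_n\longrightarrow\mathbb R\oplus\mathbb R\oplus\mathbb Z\oplus K_n$$
*is an isomorphism of groups.*

*Proof.* For $t>0$, the action of $[t]$ multiplies $V$ by $t$, multiplies $V^*$ by $1/t$, and leaves $\chi$ and $\kappa$ unchanged.

We also have
$$V(\alpha_1\times\dots\times\alpha_n)=\prod_i v_1(\alpha_i),\qquad V^*(\alpha_1\times\dots\times\alpha_n)=\frac1{n!}\prod_i v_{-1}(\alpha_i),$$
$$\chi(\alpha_1\times\dots\times\alpha_n)=\prod_i\alpha_i(0),\qquad \kappa(\langle u_1\rangle\times\dots\times\langle u_n\rangle)=\{u_1\}\cdots\{u_n\}.$$
These formulas follow by multiadditivity from the values on boxes in $\mathcal P^n_{(o)}$, because the elements $[b]-[a]$ with $a<0<b$ generate $I$.

Let $U_n$ be the subgroup generated by the products $\varphi(a)\times f$ with $f\in G_{n-2}$. Let $W_n=U_n+E\times G_{n-2}$. Both are $\Lambda$-submodules. We determine the three successive quotients of the filtration
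$$0\subset U_n\subset W_n\subset G_n .$$

**The group $U_n$.** By (6), $\langle2\rangle\varphi(a)=\varphi(a)$. Scalars in $\Lambda$ can be moved between factors, so
$$\varphi(a)\times\alpha=(\langle2\rangle\varphi(a))\times\alpha=\varphi(v_1(\alpha)a)\times\langle2\rangle .$$
Apply this to each factor and use Proposition 5. It follows that every element of $U_n$ has the form $\varphi(a)\times\langle2\rangle\times\dots\times\langle2\rangle$. This element has volume $a$. Hence $V:U_n\to\mathbb R$ is an isomorphism.

Moreover, $[2]$ acts on $U_n$ as multiplication by $2$. Comparing with the scaling behaviour above, we see that $V^*$, $\chi$ and $\kappa$ vanish on $U_n$.

**The group $W_n/U_n$.** By Proposition 6(c), $\alpha\,\omega(a)=\omega(v_{-1}(\alpha)a)$ for $\alpha\in\Lambda$. In particular $\langle\frac12\rangle\omega(a)=\omega(a)$.

By the same argument as before, every element of $W_n/U_n$ has the form $\omega(a)\times\langle\frac12\rangle\times\dots\times\langle\frac12\rangle$. Its polar volume is $a/n!$. Hence $V^*:W_n/U_n\to\mathbb R$ is an isomorphism.

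The element $[\frac12]$ acts on this quotient as multiplication by $2$. Therefore $\chi$ and $\kappa$ vanish on $W_n$.

**The group $H=G_n/W_n$.** Write $(u_1,\dots,u_n)\in H$ for the class of $\langle u_1\rangle\times\dots\times\langle u_n\rangle$. By Proposition 5, these classes generate $H$.

By Proposition 6(b), $[t]$ acts trivially on $H$ for $t>0$. By Proposition 6(a) and (3), such a class vanishes if two adjacent entries have sum $1$. From $\langle ab\rangle=\langle a\rangle+[a]\langle b\rangle$ we get
$$(\dots,ab,\dots)=(\dots,a,\dots)+(\dots,b,\dots)\qquad\text{for }a>0. \tag{9}$$

Suppose that a class $z$ has one entry $u>0$ and another entry $-1$. Since $\langle-1\rangle^2=-2\langle-1\rangle$, we have
$$-2z=\langle-1\rangle z=\langle u\rangle z'=0,$$
where $z'$ is obtained from $z$ by replacing the entry $u$ by $-1$. By (9), $z$ is twice the class in which $u$ is replaced by $\sqrt u$. That class is also killed by $2$, so $z=0$.

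Put $\xi=(-1,\dots,-1)$. Expanding by (9) now gives
$$(u_1,\dots,u_n)=(|u_1|,\dots,|u_n|)+\begin{cases}\xi&\text{if all }u_i<0,\\0&\text{otherwise.}\end{cases}$$
The expression $(|u_1|,\dots,|u_n|)$ is a homomorphism in each $u_i\in\mathbb R^\times$, and it vanishes if some $u_i=-1$. It also satisfies the Steinberg relation, because $u$ and $1-u$ are never both negative. So it defines a homomorphism $\theta:K_n\to H$, and
$$H=\mathbb Z\xi+\theta(K_n).$$
The product formulas give
$$\chi(\xi)=(-1)^n,\qquad\kappa(\xi)=0,\qquad\chi\circ\theta=0,\qquad\kappa\circ\theta=\mathrm{id}.$$
Hence $(\chi,\kappa):H\to\mathbb Z\oplus K_n$ is an isomorphism.

The map in the theorem is thus triangular with respect to the filtration, and it is an isomorphism on each of the three quotients. So it is an isomorphism. ∎

## 7. Proof of Corollary 2

Write $Z$ as in Theorem 1(ii).

(a) Composing $Z$ with a reflection replaces $\psi$ by $-\psi$ and preserves $c,\zeta,\eta$. By uniqueness, $Z$ is invariant if and only if $2\psi=0$. Since $K_n$ is divisible, this means $\psi=0$.

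(b) If $Z(2P)=Z(P)$ for all $P$, uniqueness gives $\zeta(2^na)=\zeta(a)$ and $\eta(2^{-n}a)=\eta(a)$ for all $a$. By additivity, $\zeta=\eta=0$. The converse follows from Theorem 1(i). The statement about $\mathrm{GL}(n)$ then follows from (a).

(c) We may assume that the parameter set $T$ is compact. For a rational $r>1$ close to $1$, the compact set $T'=T\cap r^{-1}T\cap r^{-2}T$ still has positive measure. For boxes $B$ with parameters in $T'$, the three quantities
$$Z(r^jB)=\big(c+\psi(\kappa(B))\big)+r^{nj}\zeta(V(B))+r^{-nj}\eta(V^*(B)),\qquad j=0,1,2,$$
are bounded. Inverting a Vandermonde matrix shows that $\psi\circ\kappa$, $\zeta\circ V$ and $\eta\circ V^*$ are separately bounded on $T'$.

As functions of the parameters of a box, $V$, $V^*$ and $(\log|b_i/a_i|)_{i=1}^n$ are smooth submersions. So they map $T'$ to compact sets of positive measure. An additive function $\mathbb R\to\mathbb R$ that is bounded on such a set is linear, by Steinhaus' theorem. Hence $\zeta$ and $\eta$ are linear.

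By (2), the multiadditive function
$$\beta(t_1,\dots,t_n)=\psi(\{\exp t_1\}\cdots\{\exp t_n\})$$
is bounded on a compact set $T''\subset\mathbb R^n$ of positive measure. Translation is continuous in $L^1$. So for every sufficiently small $h\in\mathbb R^n$ there is a point $t$ such that all $2^n$ points $t+\sum_{i\in S}h_ie_i$, $S\subset\{1,\dots,n\}$, lie in $T''$. The alternating sum of $\beta$ over these points is $\beta(h)$. Thus $\beta$ is bounded near $0$.

It follows that $\beta$ is $\mathbb R$-multilinear, so $\beta(t)=\beta(1,\dots,1)\,t_1\cdots t_n$. Finally, $\beta(1,\dots,1)=0$, because $\{a\}\{a\}=0$ and $n\ge2$. Hence $\psi=0$. ∎
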